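\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\diag}{diag}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Robust absence of mode-locking]{On robust absence of mode-locking under multi-frequency forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider analytic $\mathrm{SL}(2,\R)$-cocycles homotopic to a constant over translations of $\T^d$, $d\ge2$, and the forced circle maps they induce. We find an open set of cocycles none of which is mode-locked, or even has bounded mean motion, for any rationally independent frequency vector. In particular, there is no frequency vector for which uniform hyperbolicity is dense. For a generic analytic potential at large coupling, we show that the Schr\"odinger operator has no gaps away from the two ends of its spectrum, with no arithmetic condition on the frequencies. Both results come from a new invariant of cocycles with positive Lyapunov exponent.
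\end{abstract}

\maketitle

\section{Introduction}

The rotation number of a typical family of circle maps is a devil's staircase. In the $C^0$ topology this picture survives quasi-periodic forcing. Following Avila--Bochi--Damanik \cite{ABD} and Wang--Zhou--J\"ager \cite{WZJ}, Zhang \cite{Z} proved that mode-locked maps are dense over any minimal torus translation, and that every other forced map is a limit of linearizable ones. He also suggested, on the evidence of \cite{CS,GSV}, a negative answer to the following question:
\begin{center}\textit{Is mode-locking still generic with more regularity and more frequencies?}\end{center}
We answer it for analytic projective maps. The answer is negative for every frequency vector, and one open set of maps serves for all of them.

Fix $d\ge2$ and $h>0$, and let $\T^d_h=\{z\in\C^d/\Z^d:\max_i|\mathrm{Im}\,z_i|<h\}$. Let $C^\omega_h$ be the space of functions holomorphic on $\T^d_h$, continuous on its closure and real on $\T^d$, with the supremum norm $\|\cdot\|_h$. Let $\cA$ be the set of maps $A:\T^d\to\mathrm{SL}(2,\R)$ that have entries in $C^\omega_h$ and are homotopic to a constant. We identify $x\in\T$ with the line through $e_x=(\cos\pi x,\sin\pi x)$, and write $R_\tau$ for the rotation by the angle $\pi\tau$.

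The action of $A(\theta)$ on $\T$ has a \textit{lift} $F_\theta:\R\to\R$ that is continuous in $\theta\in\T^d$. For $\omega\in\T^d$ we put
\[
A_N(\theta)=A(\theta+(N-1)\omega)\cdots A(\theta),\qquad F^N_\theta=F_{\theta+(N-1)\omega}\circ\dots\circ F_\theta .
\]
The Lyapunov exponent is $L(\omega,A)=\lim L_N=\inf L_N$, where $L_N=\frac1N\int\log\|A_N\|$. We call $\omega$ \textit{irrational} if $1,\omega_1,\dots,\omega_d$ are rationally independent. In that case the fibered rotation number $\rho(F)=\lim F^N_\theta(x)/N$ exists and does not depend on $(\theta,x)$ \cite{H}.

\begin{defi}
Let $\omega$ be irrational. The pair $(\omega,A)$ is \textit{mode-locked} if $\tau\mapsto\rho(F+\tau)$ is constant near $0$. It has \textit{bounded mean motion} if $F^N_\theta(x)-x-N\rho(F)$ is bounded in $(N,\theta,x)$.
\end{defi}

Our obstruction to mode-locking measures a lack of central symmetry. Throughout, $\nabla=(\partial_{\theta_1},\partial_{\theta_2})$ is the gradient in the first two variables.

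\begin{defi}\label{def}
A \textit{weight} is a Lipschitz function $p:\R^2\to\C$ with $p(t\xi)=tp(\xi)$ for all $t\in\R$, negative $t$ included. Let $V\in C^\omega_h$ be non-constant. Suppose that, for some weight $p$, the image of the measure $p(\nabla V)\,d\theta$ under $V$ has a continuous density $\sigma:\R\to\C$. We say that $V$ is
\begin{itemize}
\item \textit{asymmetric} if $p$ can be chosen so that $\sigma\ne0$ on $(\min V,\max V)$;
\item \textit{asymmetric mod $1$} if $p$ can be chosen so that $\sum_{k\in\Z}\sigma(a+k)\neq0$ for all $a$.
\end{itemize}
\end{defi}

The next proposition is proved in the Appendix.

\begin{prop}\label{generic}
A Baire generic $V\in C^\omega_h$ is asymmetric, and is asymmetric mod $1$ if $\max V-\min V>1$. The function
\begin{equation}\label{example}
V(\theta)=\sin2\pi\theta_1+\sin2\pi\theta_2-\sin2\pi(\theta_1+\theta_2)
\end{equation}
has both properties.
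\end{prop}

\begin{thm}\label{thm1}
There is a non-empty open set $\cU\subset\cA$, invariant under $A\mapsto R_\tau A$ for all $\tau$, with the following property. For every $A\in\cU$ and every irrational $\omega$, the pair $(\omega,A)$ has positive Lyapunov exponent and unbounded mean motion.

If $V$ is asymmetric mod $1$ and $\lambda\ge\lambda_0(V)$, then $\cU$ contains $R_{V(\cdot)}\diag(\lambda,\lambda^{-1})$.
\end{thm}

\begin{cor}\label{cor}
Let $A\in\cU$. For every irrational $\omega$, the function $\tau\mapsto\rho(F+\tau)$ is strictly increasing on $\R$. There is no $\omega\in\T^d$ for which $(\omega,A)$ is uniformly hyperbolic.
\end{cor}

\begin{proof}
A uniformly hyperbolic cocycle has a continuous invariant section $\T^d\to\T$. Its lift $u:\R^d\to\R$ is linear plus periodic, and $F_\theta(u(\theta))-u(\theta+\omega)$ is constant. Hence uniform hyperbolicity implies bounded mean motion. This proves the second claim for irrational $\omega$, and then for all $\omega$, because uniform hyperbolicity is open in $\omega$. A mode-locked cocycle is uniformly hyperbolic \cite[Appendix C]{ABD}. So no $R_\tau A$ is mode-locked, and the first claim follows.
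\end{proof}

For example, let $M$ be a sufficiently hyperbolic projective map of the circle, given by $\diag(\lambda,\lambda^{-1})$, and let $V$ be as in \eqref{example}. Then the Arnold-type family
\[
(\theta,x)\mapsto(\theta+\omega,\ M(x)+V(\theta)+\tau)
\]
has no mode-locking interval for any irrational $\omega$, and this persists under perturbation in $\cA$. Linearizable maps have bounded mean motion, so $\cU$ contains none of these either. Thus both density theorems of \cite{Z} fail in $\cA$.

Our second result concerns the operator $(H\psi)_n=\psi_{n+1}+\psi_{n-1}+W(\theta+n\omega)\psi_n$ on $\ell^2(\Z)$. For irrational $\omega$ its spectrum $\Sigma(\omega,W)$ does not depend on $\theta$.

\begin{thm}\label{thm2}
Let $V$ be asymmetric and let $\delta>0$. If $\lambda\ge\lambda_0(V,\delta)$, then $\lambda V$ has a neighbourhood in $C^\omega_h$ such that, for every $W$ in it and every irrational $\omega$,
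\[
\big[\lambda(\min V+\delta),\ \lambda(\max V-\delta)\big]\subset\Sigma(\omega,W).
\]
\end{thm}

Recall that $\Sigma(\omega,\lambda V)\subset[\lambda\min V-2,\lambda\max V+2]$. Both theorems rest on an invariant whose definition needs no large parameter. Fix a weight $p$ and set
\[
\varphi_N(\omega,A)=\frac1N\int_{\T^d}\int_0^1p\big(\nabla F^N_\theta(x)\big)\,dx\,d\theta .
\]

\begin{thm}\label{thm3}
The set of pairs with $L(\omega,A)>0$ is open in $\{\omega\text{ irrational}\}\times\cA$. On this set the limit $\Phi(\omega,A)=\lim_{n\to\infty}\varphi_{2^n}(\omega,A)$ exists and is continuous. It vanishes at every pair with bounded mean motion.
\end{thm}

\subsection{Background and further perspective}
With one frequency the situation is the opposite. Ge, Jitomirskaya and You \cite{GJY} proved that the spectrum of an analytic Schr\"odinger operator contains no interval on which $L>0$. Wang and Xu \cite{WX} proved that uniform hyperbolicity is dense among smooth or analytic cocycles homotopic to a constant, for every irrational frequency. Corollary \ref{cor} shows that their analytic theorem fails for every frequency vector once $d\geq2$. For Arnold maps with generic continuous forcing, mode-locking is dense by \cite{WZ}.

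Chulaevsky and Sinai \cite{CS} conjectured that two-frequency operators with generic large potentials can have an interval as spectrum. The work closest to ours is that of Goldstein, Schlag and Voda \cite{GSV}; see also \cite{Pi}. They proved this for Diophantine $\omega$ and for analytic potentials satisfying certain transversality estimates, with a coupling threshold that depends on the Diophantine constants. Theorem \ref{thm2} removes the arithmetic condition in the bulk of the spectrum, and its threshold does not depend on $\omega$. It does not contain their theorem. They also treat the ends of the spectrum, and they allow some even potentials, for which our $\sigma$ vanishes identically. We also stress that our perturbations are projective. We do not decide whether nonlinear analytic perturbations of a map in $\cU$ can be mode-locked.

The integrals $\int_{\partial\Omega}p(\nu)\,ds$, with $\nu$ the unit normal, are the invariants of Hadwiger and Glur \cite{HG} for scissors congruence by translations. Grepstad and Lev \cite{GL} used invariants of this type to show that convex bounded remainder polygons are centrally symmetric. The last claim of Theorem \ref{thm3} is a non-commutative analogue of that fact.

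Our estimates also control Lyapunov exponents. Their positivity at large coupling and their continuity, for arbitrary frequency vectors, are due to Bourgain \cite{B}, with an extension to general cocycles by Powell \cite{Po}. In particular the first sentence of Theorem \ref{thm3} is known. The matrix estimates in Lemma \ref{doubling} are those behind the avalanche principle \cite{GS}.

\subsection{Idea of the proof}
The function $\theta\mapsto\lfloor F^N_\theta(x)-y\rfloor$ counts the turns made by an orbit. The number $N\varphi_N$ is the average over $x,y$ of its \textit{odd perimeter}, the integral of $p(\nu)$ over its jumps. Since $p$ is odd, this perimeter is additive on integer-valued functions. The count at time $2N$ is the sum of two counts at time $N$ and a bounded Euler cocycle (see \cite{Gh}). Where the dynamics is hyperbolic, that cocycle is determined by a much shorter time. The remaining set has small measure and controlled degree, so most of its boundary consists of nearly parallel pairs of arcs, which cancel. Hence $\varphi_{2N}$ is close to $\varphi_N$.

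For Liouville $\omega$ these estimates cannot be summed, since the non-hyperbolic set may persist for arbitrarily many scales. In Section \ref{strat} we organise the scales into nested runs, along which the dynamics is frozen at a given resolution. In Section \ref{comp} we enclose the non-hyperbolic set of each run in a thin set of low degree. There $p(\nabla F^N)$ is almost linear in $\nabla F^N$, and one integration by parts handles the whole run, however long it is. The theorems are proved in Section \ref{proofs}.

\smallskip
\noindent\textbf{Notation.} A \textit{scale} is one of the numbers $1,2,4,\dots$. A \textit{slice} is a torus $\T^2\times\{\theta'\}\subset\T^d$. A \textit{cutoff} is a Lipschitz function with values in $[0,1]$. We write $\|t\|_\T$ for the distance from $t$ to $\Z$, and $\|\cdot\|_q$ for the norm of $L^q(\T^d)$. The weight $p$ is fixed. The constants $c,C$, and those implicit in $\lesssim$, depend only on $d,h,p$ and on the constants in the hypotheses. In Sections \ref{prelim}--\ref{comp} the vector $\omega\in\T^d$ is arbitrary, and no constant depends on it.

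\section{Preliminary}\label{prelim}

\subsection{Basic properties of lifts}
For $B\in\cA$ with lift $G$, and a bounded function $\chi$, put
\[
\cP(B,\chi)=\int_{\T^d}\int_0^1\chi(\theta)\,p(\nabla G_\theta(x))\,dx\,d\theta .
\]

\begin{lemma}\label{lift}
Suppose that $\|B\|_h\le e^D$, where $D\ge1$.
\begin{enumerate}
\item For every $x$, the variation of $\theta\mapsto G_\theta(x)$ on any segment of length $1$ is $\lesssim D$. In particular $|\cP(B,\chi)|\lesssim D\|\chi\|_\infty$.
\item There are a matrix $P$ of real trigonometric polynomials of degree $\lesssim D$ and a smooth function $\tilde G_\theta(x)$ such that $P(\theta)e_x$ is a non-zero multiple of $e_{\tilde G_\theta(x)}$, and $|\tilde G-G|+|\nabla\tilde G-\nabla G|\le e^{-D}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Along the segment, $\pi G$ is, up to a constant, an argument of $g=(Be_x)_1+i(Be_x)_2$. We have $|g|\ge e^{-D}$ on the segment, and $|g|\le 2e^D$ on a complex neighbourhood of fixed size. Cover the segment by a bounded number of small discs. By Jensen's formula, $g$ has $\lesssim D$ zeros in the double of each disc. Each Blaschke factor contributes at most $2\pi$ to the variation of the argument. The zero-free factor has logarithmic derivative $\lesssim D$ on the disc, by the Borel--Carath\'eodory inequality.

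(2) Truncate the Fourier series of $B$ at degree $CD$, so that $\|P-B\|_{C^1}\le ce^{-10D}$. Then use $|Be_x|\ge e^{-D}$ and $\pi\,\partial G=\det(Be_x,\partial Be_x)/|Be_x|^2$.
\end{proof}

\subsection{Plane curves}

\begin{lemma}\label{arcs}
Let $Z\subset\T^2$ be the zero set of a non-zero real trigonometric polynomial of degree at most $D$, with $D\geq1$, and let $0<\epsilon<1$. Then $Z$ has length $\lesssim D$. It is a disjoint union of $\lesssim D^2/\epsilon$ points and smooth open arcs, and on each arc the tangent line varies by at most $\epsilon$.
\end{lemma}

\begin{proof}
Almost every coordinate circle meets $Z$ in at most $2D$ points, which bounds the length. Each of the two circles $\theta_i=\frac12$ lies in $Z$ or meets it in at most $2D$ points. Off these circles, use the coordinates $t_i=\tan\pi\theta_i$. There $Z$ is the zero set of a square-free polynomial $q(t)$ of degree $\lesssim D$, and so it has finitely many singular points. For a constant vector $\tau$ in the $\theta$-plane, $\partial_\tau q$ is again a polynomial in $t$ of degree $\lesssim D$.

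Choose unit vectors $\tau_0,\dots,\tau_k=-\tau_0$ along a half circle, with $k\lesssim1/\epsilon$ and consecutive angles below $\epsilon$. We may assume that none is parallel to a segment contained in $Z$. Then the sets $\{q=\partial_{\tau_i}q=0\}$ are finite. The remaining points of $Z$ lie in the disjoint smooth curves $\{q=0,\ \partial_{\tau_i}q\,\partial_{\tau_{i+1}}q<0\}$, whose tangents lie between $\tau_i$ and $\tau_{i+1}$. Each of these sets has $\lesssim D^2$ components, by the Ole\u{\i}nik--Petrovski\u{\i}--Thom--Milnor bound \cite[Chapter 7]{BPR}.
\end{proof}

\subsection{Plurisubharmonic functions}
We recall a standard estimate. If $v\le0$ is plurisubharmonic on $\T^d_h$ and $v(\theta_0)\ge-C_1$ for some $\theta_0\in\T^d$, then
\begin{equation}\label{cartan}
\mes\{\theta\in\T^d:v(\theta)<-t\}\le Ce^{-ct}\qquad(t>0).
\end{equation}
It follows from Cartan's estimate \cite[Lecture 11]{L} on each line through $\theta_0$, by integration in polar coordinates.

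\begin{lemma}\label{psh}
Let $v$ be continuous and plurisubharmonic on $\T^d_h$, with $0\le v\lesssim1$.
\begin{enumerate}
\item $\|v(\cdot+a)-v\|_2^2\lesssim|a|^{1/2}$ for $a\in\R^d$.
\item Suppose that $v$ is invariant under a closed subgroup $H\subset\T^d$, and let $j$ be a large integer. There is a positive $H$-invariant trigonometric polynomial $Q$ of degree $\lesssim j^4$ such that $w=\frac1{2j^4}\log Q$ satisfies
\[
\Lip w\le e^{Cj^4},\qquad \mes\{|w-v|>j^{-2}\}\le e^{-j}/2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For small $r$, let $v^r(\theta)$ be the supremum of $v$ on the complex ball of radius $r$ about $\theta$. Let $v_s(z)$ be the mean of $v$ on the complex ball of radius $s$ about $z$. Then $v\le v_s$ and $\Lip v_s\lesssim1/s$, so $v^r\le v_s+Cr/s$. The function $y\mapsto\int v(\theta+iy)\,d\theta$ is convex and bounded, so $\int_{\T^d}(v_s-v)\lesssim s$. Taking $s=\sqrt r$ gives
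\begin{equation}\label{sup}
\|v^r-v\|_1\lesssim\sqrt r .
\end{equation}
Since $v(\cdot+a)-v$ is bounded, has mean zero and is at most $v^{|a|}-v$, this proves (1).

For (2), view $\T^d_h$ as a product of annuli, which is a bounded pseudoconvex domain. Put $m=j^4$. Let $(f_i)$ be an orthonormal basis of the holomorphic functions in $L^2(e^{-2mv})$, and let $b=\sum|f_i|^2$. The function $b$ does not depend on the basis, so it is $H$-invariant. Demailly's approximation theorem \cite[Proposition 3.1]{D} states that
\[
C^{-1}e^{2mv(z)}\le b(z)\le Cr^{-2d}\sup_{|z'-z|<r}e^{2mv(z')}
\]
whenever the ball lies in the domain, with $C$ depending only on the domain.

Thus $b\gtrsim1$ on $\T^d$. Moreover $b|_{\T^d}$ has the holomorphic extension $\sum f_i(z)\overline{f_i(\bar z)}$, which is bounded by $e^{Cm}$ on $\T^d_{h/2}$. A Fourier truncation $Q$ of degree $\lesssim m$ therefore satisfies $b/2\le Q\le2b$ and $\Lip Q\le e^{Cm}$, and it is $H$-invariant. With $r=e^{-4j}$ we get $v-Cj^{-4}\le w\le v^r+Cj^{-3}$. Now use \eqref{sup} and Markov's inequality.
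\end{proof}

\section{Stratification}\label{strat}

Let $j$ be a large integer. A scale $N$ is \textit{$j$-quiet} if $N\ge e^{j^6}$ and there is no $k\in\Z^d$ with
\[
|k|\le e^{j^5},\qquad e^{-j^6}<N\|k\cdot\omega\|_\T<e^{j^6}.
\]
A $(j+1)$-quiet scale is $j$-quiet, and each scale is $j$-quiet for only finitely many $j$. In this section we write $K=e^{j^5}$ and $R=e^{j^6}$.

\begin{lemma}\label{count}
The number of scales that are not $j$-quiet is $\lesssim j^6$.
\end{lemma}

\begin{proof}
Among the integer vectors with $|k|\le K$, choose $k_1,\dots,k_d$ in turn, so that $k_i$ minimises $\|k\cdot\omega\|_\T$ outside the span of $k_1,\dots,k_{i-1}$. Let $\delta_1\le\dots\le\delta_d$ be the minima.

Given $0<|k|\le K$, let $i$ be the least index with $k$ in the span of $k_1,\dots,k_i$. Then $\|k\cdot\omega\|_\T\ge\delta_i$. By Cramer's rule, $qk=\sum_{l\le i}c_lk_l$ with integers $q\geq1$ and $c_l$ of size $\lesssim K^d$. Either $\|k\cdot\omega\|_\T\ge1/(2q)$, or $\|k\cdot\omega\|_\T\le\|qk\cdot\omega\|_\T\lesssim K^d\delta_i$. So all the numbers $\|k\cdot\omega\|_\T$ lie in $[cK^{-d},1]$ or in one of the intervals $[\delta_i,CK^d\delta_i]$. Each interval excludes $\lesssim j^6$ scales, and so does the condition $N\ge R$.
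\end{proof}

Suppose that $\|g(\cdot+a)-g\|_2^2\lesssim|a|^{1/2}$. Averaging over $|a|\le1/K'$ gives
\begin{equation}\label{tail}
\sum_{|k|>K'}|\hat g(k)|^2\lesssim K'^{-1/2}\qquad(K'\ge1).
\end{equation}

\begin{lemma}\label{frozen}
Let $N'\le N''$ be scales such that all scales in $[N',N'']$ are $j$-quiet. There are a closed subgroup $H\subset\T^d$ and $\beta\in\R^d$, with $\omega-\beta\in H$ and $N''|\beta|\le e^{-j^6/2}$, for which the following holds. If
\[
\|g(\cdot+a)-g\|_2^2\lesssim|a|^{1/2}\quad(a\in\R^d),\qquad\|g(\cdot+\omega)-g\|_2\lesssim e^j/N',
\]
and $\bar g$ is the average of $g$ over $H$, then
\[
\|g(\cdot+l\omega)-\bar g\|_2\lesssim e^{-j^5/4}\qquad\text{for all integers }|l|\le2N''.
\]
\end{lemma}

\begin{proof}
Each $k$ with $|k|\le K$ is either \textit{slow}, meaning $N''\|k\cdot\omega\|_\T\le1/R$, or \textit{fast}, meaning $N'\|k\cdot\omega\|_\T\ge R$. Let $H$ be the annihilator of the slow vectors.

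Take a maximal linearly independent family $(k_i)$ of slow vectors. By Cramer's rule there is $\beta$ with $k_i\cdot(\omega-\beta)\in\Z$ for all $i$, and $N''|\beta|\lesssim K^d/R$. For any slow $k$, the number $k\cdot(\omega-\beta)$ is rational with denominator $\lesssim K^d$, and lies within $CK^{d+1}/R$ of $\Z$. It is therefore an integer, and $\omega-\beta\in H$.

The function $g-\bar g$ has no slow modes. Its fast modes have total $L^2$ norm $\lesssim e^j/R$, by the second hypothesis. With \eqref{tail} we get $\|g-\bar g\|_2\lesssim K^{-1/4}$. Finally, $\|\bar g(\cdot+l\omega)-\bar g\|_2\le\|g(\cdot+l\beta)-g\|_2\lesssim R^{-1/8}$.
\end{proof}

\section{Comparison lemmata}\label{comp}

\subsection{Cancellation of the odd perimeter}
Let $Z$ and $D$ be as in Lemma \ref{arcs}, and let $n:\T^2\setminus Z\to\Z$ be locally constant. Define
\[
\Per(n,\chi)=\int_Z\chi\,(n^+-n^-)\,p(\nu)\,ds,
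\]
where $\nu$ is a unit normal and $n^\pm$ is the value of $n$ on the side of $\pm\nu$. Since $p$ is odd, the choice of $\nu$ does not matter. Enlarging $Z$ does not change the integral. Hence $\Per$ is additive in $n$.

\begin{lemma}\label{cancel}
If $|n|\lesssim1$ and $\chi$ is a cutoff, then $|\Per(n,\chi)|\lesssim D\big(\int\chi|n|\big)^{1/3}+\Lip\chi$.
\end{lemma}

\begin{proof}
By additivity we may assume that $n$ is the indicator function of a set $\Omega$. Take any $\epsilon>0$ with $\int_\Omega\chi\le\epsilon^3$. We may assume that $\epsilon$ is small, since $Z$ has length $\lesssim D$. Apply Lemma \ref{arcs} and put $r=\epsilon^2/D$. Call a point of $Z$ \textit{regular} if it lies on an arc which continues for a length greater than $r$ on both sides of it. The other points have total length $\lesssim rD^2/\epsilon=\epsilon D$.

We claim that the angle $\alpha\in[0,\pi/2]$ between the tangent lines at two regular points $a,b$ satisfies
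\begin{equation}\label{angle}
\alpha\lesssim\epsilon+|a-b|/r.
\end{equation}
Suppose instead that $\alpha>C(\epsilon+|a-b|/r)$ with $C$ large. Then $a$ and $b$ lie on different arcs. Near $a$, the first arc is a graph of slope at most $2\epsilon$ over an interval of radius $r/2$ in its tangent line. The height of $b$ above or below this graph is $\lesssim|a-b|$. As we follow the second arc in a suitable direction, the height decreases at a rate $\gtrsim\alpha$. So it reaches zero within length $r/4$. This is impossible, since the arcs are disjoint.

Write $p(\nu)=\nu_1p_1+\nu_2p_2$, where $p_i=\nu_ip(\nu)$. Each $p_i$ is even in $\nu$, so it is a Lipschitz function of the tangent line. Almost every circle $\ell$ in the $i$th coordinate direction meets $\Omega$ in $\lesssim D$ intervals $(a,b)$, and
\[
\Per(n,\chi)=\sum_{i=1,2}\int\sum_{(a,b)}\big(\chi p_i(a)-\chi p_i(b)\big)\,d\ell .
\]
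Circles that miss $Z$ contribute nothing. The intervals with an irregular endpoint contribute $\lesssim\epsilon D$. For the other intervals, \eqref{angle} gives
\[
|\chi p_i(a)-\chi p_i(b)|\lesssim|b-a|\Lip\chi+\Big(\epsilon+\frac{|b-a|}r\Big)\min_{[a,b]}\chi .
\]
Their total contribution is $\lesssim\Lip\chi+\epsilon D+r^{-1}\int_\Omega\chi\lesssim\Lip\chi+\epsilon D$.
\end{proof}

\begin{prop}\label{compare}
Let $B^1,\dots,B^k\in\cA$, $k\le6$, have lifts $G^i$ and satisfy $\|B^i\|_h\le e^D$, with $D\geq1$. Let $c_i=\pm1$ be fixed signs. On some probability space, let $c_0$ be a random integer and let $(x_i,y_i)$ be random points, each uniformly distributed in $[0,1]^2$. Put
\[
n(\theta)=c_0+\sum_{i=1}^kc_i\lfloor G^i_\theta(x_i)-y_i\rfloor .
\]
If $|n|\lesssim1$ and $\chi$ is a cutoff, then
\[
\Big|\sum_{i=1}^kc_i\cP(B^i,\chi)\Big|\lesssim D\Big(e^{-D}+\mathbb E\int\chi|n|\Big)^{1/3}+\Lip\chi .
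\]
\end{prop}

\begin{proof}
Replace each $G^i$ by the function $\tilde G^i$ of Lemma \ref{lift}(2), and call the resulting function $\tilde n$. This changes the integrals $\cP$ by $O(e^{-D})$. Also $|\tilde n|\lesssim1$ and $\mathbb E|\tilde n(\theta)-n(\theta)|\lesssim e^{-D}$, because
\begin{equation}\label{floor}
\int_0^1\big|\lfloor a-y\rfloor-\lfloor b-y\rfloor\big|\,dy=|a-b|.
\end{equation}
Fix a slice. Almost surely, $\prod_i\det(P^i(\theta)e_{x_i},e_{y_i})$ is a non-zero trigonometric polynomial of degree $\lesssim D$ on it, and $\tilde n$ is locally constant off its zero set. By the coarea formula,
\[
\int_0^1\Per\big(\lfloor\tilde G^i(x)-y\rfloor,\chi\big)\,dy=\int_{\rm slice}\chi\,p(\nabla\tilde G^i(x)).
\]
Use additivity, apply Lemma \ref{cancel} to $\tilde n$, and average over the slices and the probability space with H\"older's inequality.
\end{proof}

\subsection{Thin sets}

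\begin{lemma}\label{thin}
Let $\Omega\subset\T^d$ be an open set of measure at most $\mu$, where $\mu>0$ is small. Suppose that $\partial\Omega$ lies in the zero set of a non-zero real trigonometric polynomial of degree at most $m$, with $m\geq1$. Let $\zeta$ be a cutoff vanishing off $\Omega$. Let $g_0,g_1\in C^1(\T^d)$ have variation $\lesssim1$ on every segment of length $1$. Then
\[
\Big|\int\zeta\,\big(p(\nabla g_0)-p(\nabla g_1)\big)\Big|\lesssim m^2\mu^{1/6}+m^2\mu^{-1/2}(1+\Lip\zeta)\|g_0-g_1\|_1 .
\]
\end{lemma}

\begin{proof}
Put $s=\mu^{1/3}$. The integral over any slice is $\lesssim1$. So, at a cost $\lesssim s$, we may discard the slices on which $\Omega$ has area greater than $s^2$ or the polynomial vanishes identically. In any other slice, each point of $\Omega$ lies within $s$ of the zero set $Z$.

Apply Lemma \ref{arcs} with $\epsilon=\sqrt s$, and cut the arcs into pieces of length at most $\sqrt s$. This divides $Z$ into $\lesssim m^2s^{-1/2}$ pieces $Z_i$, some of them points. The $2s$-neighbourhood of $Z_i$ lies in a rectangle of width $\lesssim s$ and length less than $1$. Let $\tau_i$ be its long direction and $\nu_i$ a unit normal. For $g=g_0,g_1$, the integral of $|\partial_{\tau_i}g|$ over this rectangle is $\lesssim s$.

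Let $b_i$ be a $1/s$-Lipschitz cutoff equal to $1$ within distance $s$ of $Z_i$ and to $0$ beyond distance $2s$. Put $b_0=0$ and $\kappa_i=\max_{l\le i}b_l-\max_{l<i}b_l$. Then $0\le\kappa_i\le b_i$, $\Lip\kappa_i\le2/s$, and $\sum\kappa_i=1$ on $\Omega$. Since $p$ is Lipschitz, and linear on the line $\R\nu_i$,
\[
|p(\nabla g)-p(\nu_i)\partial_{\nu_i}g|\lesssim|\partial_{\tau_i}g|.
\]
Thus, up to an error $\lesssim m^2\sqrt s$, the integral over the slice equals
\[
\sum_ip(\nu_i)\int\zeta\kappa_i\,\partial_{\nu_i}(g_0-g_1).
\]
Integrate by parts, and then integrate over the slices.
\end{proof}

\subsection{One doubling}
For the rest of this section we fix $A\in\cA$ and $\Lambda\ge100$ such that
\begin{equation}\label{standing}
\sup_{\T^d}\|A\|\le e^\Lambda,\qquad\|A\|_h\le e^{C_0\Lambda}.
\end{equation}
Constants may depend on $C_0\geq1$, but not on $A$ or $\Lambda$. Put
\[
u_N=\frac{\log\|A_N\|}{N\Lambda},\qquad g_N(\theta,x)=\frac{F^N_\theta(x)}{N\Lambda},\qquad
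I_N(\chi)=\Big(\frac{\cP(A_N,\chi)}{N\Lambda},\ \int\chi u_N\Big).
\]
Thus $I_N(1)=(\varphi_N,L_N)/\Lambda$. The function $u_N$ is plurisubharmonic with values in $[0,C_0]$. On $\T^d$ it satisfies $u_N\le1$ and $|u_N(\cdot+\omega)-u_N|\le2/N$.

By Lemma \ref{lift}, $g_N(\cdot,x)$ has variation $\lesssim1$ on unit segments. So it has bounded oscillation, and $\|g_N(\cdot+a,x)-g_N(\cdot,x)\|_2^2\lesssim|a|$. Every lift $G$ of a circle homeomorphism satisfies $|G(x)-x-G(0)|\le1$. Hence, for $x\in[0,1]$ and $q\ge1$,
\begin{equation}\label{additive}
\begin{split}
&|g_N(\theta+\omega,x)-g_N(\theta,x)|\lesssim1/N,\\
&\Big|g_{qN}(\theta,x)-\frac1q\sum_{i=0}^{q-1}g_N(\theta+iN\omega,x)\Big|\lesssim1/N .
\end{split}
\end{equation}

Let $x,y,z$ be independent and uniformly distributed in $[0,1]$, and define
\begin{equation}\label{euler}
E_N(\theta)=\lfloor F^{2N}_{\theta-N\omega}(x)-z\rfloor-\lfloor F^N_{\theta-N\omega}(x)-y\rfloor-\lfloor F^N_\theta(y)-z\rfloor .
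\end{equation}
With $x_N=F^N_{\theta-N\omega}(x)$ and $z_N=(F^N_\theta)^{-1}(z)$, we have $E_N=e(x_N,y,z_N)$, where
\[
e(a,y,b)=\lfloor a-b\rfloor-\lfloor a-y\rfloor-\lfloor y-b\rfloor\in\{0,1\}.
\]
The function $e$ descends to $\T^3$ and is locally constant on triples of distinct points.

\begin{lemma}\label{doubling}
Let $M<N$ be scales and let $\chi$ be a cutoff. Call $\theta$ \emph{good} if the numbers $u_{2M}(\theta-M\omega)$, $u_T(\theta)$ and $u_T(\theta-T\omega)$ are at least $0.9$ for all scales $T\in[M,N]$. Let $\mu$ be the measure of the set of points of $\{\chi>0\}$ that are not good. Then
\[
|I_{2N}(\chi)-I_N(\chi)|\lesssim\mu^{1/3}+e^{-M}+\frac MN+\frac{\Lip\chi}N+\|\chi(\cdot+N\omega)-\chi\|_\infty .
\]
\end{lemma}

\begin{proof}
For $B\in\mathrm{SL}(2,\R)$ with $\|B\|>1$, let $U(B)$ be the image of the most expanded direction. Then $U(B^{-1})$ is the most contracted direction. The singular value decomposition gives
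\begin{gather}
\sin\angle\big(U(B_2B_1),U(B_2)\big)\le\frac{\|B_1\|}{\|B_2\|\,\|B_2B_1\|},\label{sv1}\\
0\le\frac{\|B_2B_1\|}{\|B_2\|\,\|B_1\|}-\sin\angle\big(U(B_1),U(B_2^{-1})\big)\le\|B_1\|^{-2}+\|B_2\|^{-2},\label{sv2}\\
\tan\angle\big(Be_x,U(B)\big)=\|B\|^{-2}\cot\angle\big(e_x,U(B^{-1})\big).\label{sv3}
\end{gather}
Let $\theta$ be good. Put $U_T=U(A_T(\theta-T\omega))$, $S_T=U(A_T(\theta)^{-1})$ and $b=e^{-M\Lambda}$. By \eqref{sv1}, the angles $\angle(U_{2T},U_T)$ and $\angle(S_{2T},S_T)$ are at most $2e^{-1.7T\Lambda}$ for $M\le T<N$. Summing these bounds, and using \eqref{sv2}, we get
\[
\angle(U_N,U_M),\ \angle(S_N,S_M)\le4b^{1.7},\qquad\angle(U_M,S_M)\ge b^{0.2}/2 .
\]
By \eqref{sv2} again,
\[
0\le\tfrac12\big(u_N(\theta)+u_N(\theta-N\omega)\big)-u_{2N}(\theta-N\omega)\lesssim M/N .
\]
At all other points this expression lies in $[0,1]$. Integrating against $\chi$ and changing variables bounds the second component of $I_{2N}(\chi)-I_N(\chi)$.

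For the first component, let $\theta$ again be good. By \eqref{sv3}, the following hold in $\T$ with probability $1-O(b^{1/2})$: the points $x_M,x_N$ are within $b$ of $U_M$; the points $z_M,z_N$ are within $b$ of $S_M$; and $y$ is at distance greater than $b$ from both $U_M$ and $S_M$. In that event $E_N(\theta)=E_M(\theta)$. Hence $\mathbb E\int\chi|E_N-E_M|\lesssim\mu+b^{1/2}$.

Apply Proposition \ref{compare} to the six terms of $E_N-E_M$ given by \eqref{euler}, with $D=2C_0N\Lambda$. The three integrals coming from $E_M$ are $\lesssim M\Lambda$, by Lemma \ref{lift}. With $\chi'=\chi(\cdot+N\omega)$, we obtain
\[
|\cP(A_{2N},\chi')-\cP(A_N,\chi')-\cP(A_N,\chi)|\lesssim N\Lambda(\mu+b^{1/2})^{1/3}+M\Lambda+\Lip\chi .
\]
Replacing $\chi'$ by $\chi$ costs $\lesssim N\Lambda\|\chi'-\chi\|_\infty$. Divide by $2N\Lambda$.
\end{proof}

\subsection{Concatenation}

\begin{prop}\label{concat}
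There is $j_*=j_*(d,h,p,C_0)$ such that the following holds under \eqref{standing}. Let $j_0\ge j_*$ be an integer, let $N_1$ be the least scale with $N_1\ge e^{2j_0}$, and let $N_*\ge N_1$ be a scale. Suppose that
\begin{equation}\label{hyp}
\mes\{u_N<0.99\}\le e^{-j_0}
\end{equation}
for all scales $N\le N_*$. Then $|I_{2N_*}(1)-I_{N_1}(1)|\le e^{-j_0/10}$.
\end{prop}

\begin{proof}
The set of all scales in $[N_1,N_*]$ is the \textit{run of level $j_0$}. For $j>j_0$, a \textit{run of level $j$} is a maximal string of consecutive $j$-quiet scales in $[N_1,N_*]$. Such a run $W$ lies in a unique run $W^+$ of level $j-1$. By Lemma \ref{count}, there are $\lesssim j^6$ runs of level $j$. Put $\gamma_{j_0}=0.99$ and $\gamma_j=\gamma_{j-1}-5j^{-2}$, so that $\gamma_j\ge0.9$.

\smallskip
\textbf{Step 1: the cutoffs.} For each run $W=[N',N'']$ of level $j$, we construct a cutoff $\chi_W$ such that
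\begin{equation}\label{P}
\mes\{\theta:\chi_W(\theta)>0,\ u_T(\theta+l\omega)<\gamma_j\}\le e^{-j}
\end{equation}
for all scales $T\in[e^{-j}N'/2,N'']$ and all integers $|l|\le N''$. At level $j_0$ we take $\chi_W=1$.

Let $j>j_0$, and suppose that $\chi_{W^+}$ has been constructed. Take $H$ and $\beta=\beta_W$ from Lemma \ref{frozen}. By Lemma \ref{psh}(1), that lemma applies to each $u_T$ in the above range. Let $v$ be the average of $u_{N''}$ over $H$, a plurisubharmonic function. By subadditivity, $u_{N''}$ is at most the mean of the functions $u_T(\cdot+iT\omega)$, $0\le i<N''/T$. These functions and $u_T(\cdot+l\omega)$ are all close to $\bar u_T$. Therefore
\begin{equation}\label{close}
\|u_{N''}-v\|_2+\big\|\big(v-u_T(\cdot+l\omega)\big)_+\big\|_2\lesssim e^{-j^5/4}.
\end{equation}

Let $w$ be given by Lemma \ref{psh}(2). Let $\psi_W$ equal $0$ where $w\le\gamma_{j-1}-3j^{-2}$, equal $1$ where $w\ge\gamma_{j-1}-2j^{-2}$, and be affine in $w$ in between. Define
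\[
\chi_W=\chi_{W^+}\psi_W,\qquad\zeta_W=\chi_{W^+}(1-\psi_W).
\]
The function $\psi_W$ is $H$-invariant. By induction, $\psi_W$, $\chi_W$ and $\zeta_W$ have Lipschitz constants at most $e^{Cj^4}$. By \eqref{close}, we have $u_T(\cdot+l\omega)\ge w-2j^{-2}$ off a set of measure $e^{-j}$. This proves \eqref{P}.

The function $\zeta_W$ vanishes off the open set
\[
\Omega_W=\{\chi_{W^+}>0\}\cap\{w<\gamma_{j-1}-2j^{-2}\}.
\]
By \eqref{close}, we have $u_{N''}\le w+2j^{-2}$ off a set of measure $e^{-j}$. So \eqref{P} for $W^+$, with $T=N''$ and $l=0$, gives $\mes\Omega_W\le4e^{-j}$. Moreover, $\Omega_W$ is defined by at most $j$ strict trigonometric polynomial inequalities of degree $\lesssim j^4$. Its boundary therefore lies in the zero set of a non-zero trigonometric polynomial of degree $\lesssim j^5$.

For a scale $N\in[N_1,N_*]$, let $W(N)$ be the run of highest level containing $N$. Then $1=\chi_{W(N)}+\sum_{W\ni N}\zeta_W$. Here and below, sums over $W$ range over the runs of level greater than $j_0$. Telescoping gives
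\begin{equation}\label{telescope}
\begin{split}
I_{2N_*}(1)-I_{N_1}(1)={}&\sum_N\big(I_{2N}(\chi_{W(N)})-I_N(\chi_{W(N)})\big)\\
&+\sum_{W=[N',N'']}\big(I_{2N''}(\zeta_W)-I_{N'}(\zeta_W)\big).
\end{split}
\end{equation}

\smallskip
\textbf{Step 2: the first sum.} If $W(N)$ has level $j$, then $N$ is not $(j+1)$-quiet. So there are $\lesssim j^6$ such scales. Apply Lemma \ref{doubling}, with $M$ the largest scale not exceeding $e^{-j}N$. Then $M\ge e^j/2$, and \eqref{P} gives $\mu\lesssim je^{-j}$. Also $\Lip\chi_{W(N)}\le e^{-j}N$: for $j=j_0$ the cutoff is constant, and otherwise $N\ge e^{j^6}$. Hence the first four terms in Lemma \ref{doubling} are $\lesssim(je^{-j})^{1/3}$.

By the invariance of each $\psi_W$, the last term is at most $\sum_{W\ni N}N|\beta_W|\Lip\psi_W$. Sum this over $N$. The scales of a run form a geometric progression, so a run of level $j$ contributes at most $2N''|\beta_W|e^{Cj^4}\le e^{-j}$. Thus the first sum in \eqref{telescope} is $\lesssim\sum_{j\ge j_0}j^7e^{-j/3}$.

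\smallskip
\textbf{Step 3: the second sum.} Let $W=[N',N'']$ have level $j$. The second component of its term is at most $\mes\Omega_W$ in modulus. For the first component, fix $x\in[0,1]$. Lemma \ref{frozen} applies to $g_{N'}(\cdot,x)$, and with \eqref{additive} it gives
\[
\|g_{2N''}(\cdot,x)-g_{N'}(\cdot,x)\|_2\lesssim e^{-j^5/4}.
\]
Apply Lemma \ref{thin} and integrate in $x$. The first component is
\[
\lesssim j^{10}e^{-j/6}+j^{10}e^{j/2}e^{Cj^4}e^{-j^5/4}\lesssim j^{10}e^{-j/6}.
\]

Altogether, \eqref{telescope} is $\lesssim\sum_{j\ge j_0}j^{16}e^{-j/6}$ in modulus. This is at most $e^{-j_0/10}$ if $j_*$ is large.
\end{proof}

\section{Proof of the main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\omega$ be irrational and $L=L(\omega,A)>0$. Put $C_0=1+(1+\log\|A\|_h)/L$ and fix a large $j_0\ge j_*$. For a scale $N_0$, put $\Lambda=1.001N_0L$. By unique ergodicity \cite{F}, $\sup_{\T^d}\|A_{N_0}\|<e^\Lambda$ if $N_0$ is large. Then, for $(\omega',A')$ near $(\omega,A)$, the iterate $(N_0\omega',A'_{N_0})$ satisfies \eqref{standing}.

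The functions $u_N$ of this iterate satisfy $|u_N(\cdot+\omega')-u_N|\lesssim1/N_0$. By Lemma \ref{psh}(1) and \eqref{tail}, for every $K\geq1$,
\[
\Big\|u_N-\int u_N\Big\|_2^2\lesssim K^{-1/2}+\Big(N_0\min_{0<|k|\le K}\|k\cdot\omega'\|_\T\Big)^{-2}.
\]
Choose $K$, then $N_0$, then the neighbourhood, so that the left side is at most $10^{-6}e^{-j_0}$ for all $N$. Then $\int u_N\ge0.995$ implies \eqref{hyp}.

At $(\omega,A)$ we have $\int u_N>0.999$ for all $N$. Shrink the neighbourhood so that $\int u_N\ge0.998$ for $N\le N_1$. By induction on $N_*$, Proposition \ref{concat} gives $\int u_N\ge0.998-e^{-j_0/10}\geq0.995$ at all scales. So throughout the neighbourhood we have $L(\omega',A')>0$ and
\[
|\varphi_N(\omega',A')-\varphi_{N_0N_1}(\omega',A')|\le2Le^{-j_0/10}\qquad\text{for all scales }N\ge N_0N_1.
\]
Each $\varphi_N$ is continuous and $j_0$ is arbitrarily large. Hence $\Phi$ exists and is continuous.

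Now suppose that $(\omega,A)$ has bounded mean motion, and write $\rho=\rho(F)$. Let $u(\theta)\in[0,1)$ be the unstable Oseledets direction. The functions $F^N_\theta(u(\theta))-u(\theta)-N\rho$ are the Birkhoff sums of a single function, and they are uniformly bounded. So they equal $\kappa(\theta+N\omega)-\kappa(\theta)$ for some $\kappa\in L^2(\T^d)$.

For almost every $(\theta,x)$, the distance from $F^N_\theta(x)-F^N_\theta(u(\theta))$ to $\Z$ tends to zero. Since the maps $F_\theta$ are equicontinuous and commute with integer translations, this difference converges to an integer $k(\theta,x)$. Thus, in $L^1(\T^d\times[0,1])$,
\[
F^N_\theta(x)-N\rho=\kappa(\theta+N\omega)-\kappa(\theta)+u(\theta)+k(\theta,x)+o(1).
\]
Choose a sequence of scales along which $N\omega\in\T^d$ and the fractional part of $N\rho$ converge. Along it, $F^N_\theta(x)-\lfloor N\rho\rfloor$ converges in $L^1$. For $M<N$ in this sequence, the function
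\[
n=\lfloor F^N_\theta(x)-y\rfloor-\lfloor F^M_\theta(x)-y\rfloor-\lfloor N\rho\rfloor+\lfloor M\rho\rfloor
\]
is uniformly bounded. By \eqref{floor}, $\mathbb E\int|n|\to0$ as $M\to\infty$, uniformly in $N$. Proposition \ref{compare} gives $|\varphi_N-\frac MN\varphi_M|\to0$ in the same sense. Letting $N\to\infty$ and then $M\to\infty$, we get $\Phi(\omega,A)=0$.
\end{proof}

For the other two theorems we compare $\Phi$ with $\varphi_1$, which does not depend on $\omega$.

\begin{prop}\label{large}
Let $C_1\ge1$, and let $\lambda$ be large in terms of $d,h,p,C_1$. Suppose that $A=(a_{ik})\in\cA$ satisfies
\[
\|A\|_h<C_1\lambda,\qquad\max_{\T^d}|a_{11}|>\lambda/C_1,\qquad|a_{12}|,|a_{21}|,|a_{22}|<C_1\ \text{ on }\T^d.
\]
Then $L_N\ge\log\lambda-C$ and $|\varphi_N-\varphi_1|\le\lambda^{-c}$, for all $\omega\in\T^d$ and all scales $N$.
\end{prop}

\begin{proof}
We have \eqref{standing} with $\Lambda=\log(C_1\lambda)$ and $C_0=1$. Apply \eqref{cartan} to $\log|a_{11}|-\Lambda$. This gives $\int\log|a_{11}|\ge\Lambda-C$ and $\mes\{|a_{11}|<\lambda^{1/2}\}\le\lambda^{-c_1}$, with $0<c_1<1/4$.

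Where $|a_{11}|\ge\lambda^{1/2}$, the matrix $A$ maps the cone $|\xi_2|\le\lambda^{1/8}|\xi_1|$ into the cone $|\xi_2|\le\lambda^{-1/8}|\xi_1|$, and multiplies $|\xi_1|$ by at least $|a_{11}|/2$. The same holds for $A^{-1}$ with the coordinates exchanged.

First let $N\le\lambda^{c_1/2}$. Off a set of measure $\lesssim\lambda^{-c_1/2}$, these facts apply at all the points $\theta+l\omega$, $|l|\le N$. Hence $L_N\ge\Lambda-C_2$ for some constant $C_2$. For such $\theta$, with probability $1-O(\lambda^{-1/8})$, the points $x_N$ and $z_N$ lie within $\lambda^{-1/8}$ of $0$ and $\frac12$ in $\T$ respectively, and $E_N(\theta)=e(0,y,\frac12)$. Proposition \ref{compare}, with $n=E_N-e(0,y,\frac12)$ and $\chi=1$, gives
\begin{equation}\label{initial}
|\varphi_{2N}-\varphi_N|\lesssim\Lambda\lambda^{-c_1/6}\qquad(N\le\lambda^{c_1/2}).
\end{equation}

Next apply \eqref{cartan} to $\Lambda(u_N-1)$. There is $c_2>0$ such that, for any $N$,
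\[
L_N\ge\Lambda-C_2-1\quad\Longrightarrow\quad\mes\{u_N<0.99\}\le\lambda^{-c_2}.
\]
Take $j_0=\lfloor\min(c_2,c_1/5)\log\lambda\rfloor$, so that $N_1\le\lambda^{c_1/2}$ and $\lambda^{-c_2}\le e^{-j_0}$. Since $\Lambda e^{-j_0/10}<1$, Proposition \ref{concat} and induction on $N_*$ give $L_N\ge\Lambda-C_2-1$ at all scales. They also give $|\varphi_N-\varphi_{N_1}|\le\Lambda e^{-j_0/10}$ for all scales $N\ge N_1$. Add \eqref{initial} over the $\lesssim\log\lambda$ scales below $N_1$.
\end{proof}

Combining this with Theorem \ref{thm3}, we obtain the following criterion.
\begin{itemize}
\item[$(*)$] If $A$ is as in Proposition \ref{large} and $|\varphi_1(A)|>\lambda^{-c}$, then $(\omega,A)$ has positive Lyapunov exponent and unbounded mean motion for every irrational $\omega$.
\end{itemize}
The hypotheses of $(*)$ are open in $A$ and do not involve $\omega$.

\begin{proof}[Proof of Theorem \ref{thm1}]
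Let $\cU_0$ be the interior of the set of $A\in\cA$ that satisfy the conclusion of $(*)$. It is invariant under conjugation by constant matrices. Let $\cU$ be the set of $A$ such that $R_\tau A\in\cU_0$ for all $\tau$. It is invariant under rotations, and it is open because the rotations form a compact group. By Proposition \ref{generic}, it remains only to prove the last claim of the theorem.

Let $V$ be asymmetric mod $1$, take $p$ and $\sigma$ from Definition \ref{def}, and put $\sigma^*(a)=\sum_k\sigma(a+k)$. Let $\Delta=\diag(\lambda^{1/2},\lambda^{-1/2})$, with lift $G$. The cocycle $R_{V+\tau}\Delta^2$ is conjugate to
\[
B_\tau=\Delta R_{V+\tau}\Delta=\begin{pmatrix}\lambda\cos\pi(V+\tau)&-\sin\pi(V+\tau)\\ \sin\pi(V+\tau)&\lambda^{-1}\cos\pi(V+\tau)\end{pmatrix}.
\]
This satisfies the hypotheses of Proposition \ref{large}, with $C_1$ depending only on $V$. Its lift is $x\mapsto G(G(x)+V(\theta)+\tau)$. Hence
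\begin{align*}
\varphi_1(B_\tau)&=\int_0^1\!\!\int_\R G'(G(x)+a+\tau)\,\sigma(a)\,da\,dx\\
&=\int_0^1\!\!\int_0^1\sigma^*\big(G^{-1}(y)-G(x)-\tau\big)\,dy\,dx .
\end{align*}
As $\lambda\to\infty$, we have $G(x)\to0$ and $G^{-1}(y)\to\frac12$ mod $1$ almost everywhere. So $\varphi_1(B_\tau)\to\sigma^*(\frac12-\tau)$ uniformly in $\tau$. Since $\min|\sigma^*|>0$, $(*)$ gives $B_\tau\in\cU_0$ for all $\tau$ once $\lambda$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $J=[\min V+\delta,\max V-\delta]$. For $a\in J$, the Schr\"odinger cocycle at the energy $\lambda a$ is
\[
A=\begin{pmatrix}\lambda(a-V)&-1\\1&0\end{pmatrix}.
\]
It satisfies the hypotheses of Proposition \ref{large}, with $C_1$ depending only on $V$. Its lift obeys $\cot\pi F_\theta(x)=\lambda(a-V(\theta))-\tan\pi x$, so
\[
\nabla F_\theta(x)=\frac1\pi\,\frac{\lambda\nabla V(\theta)}{1+(\lambda(a-V(\theta))-\tan\pi x)^2}.
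\]
Integration in $x$ convolves two Cauchy kernels, and gives
\[
\varphi_1(A)=\frac1\pi\int_\R\frac{2\lambda\,\sigma(t)}{4+\lambda^2(a-t)^2}\,dt .
\]
As $\lambda\to\infty$ this tends to $\sigma(a)$ uniformly, and $\min_J|\sigma|>0$. So for large $\lambda$, $(*)$ applies for all $a\in J$. By compactness of $J$, it still applies when $\lambda V$ is replaced by any nearby $W$.

As in the proof of Corollary \ref{cor}, none of these cocycles is uniformly hyperbolic. By Johnson's theorem \cite{J}, the spectrum is the set of energies at which the cocycle is not uniformly hyperbolic. Hence $\lambda J\subset\Sigma(\omega,W)$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Proposition \ref{generic}]
By the coarea formula, the density in Definition \ref{def} is
\[
\sigma_V(a)=\int_{\{V=a\}}\frac{p(\nabla V)}{|dV|}\,dS,
\]
where $dV$ is the differential in all $d$ variables.

\smallskip
\textbf{The example.} We may take $d=2$. Put $\theta_3=1-\theta_1-\theta_2$, so that $V=4\prod_{i=1}^3\sin\pi\theta_i$. Then $V>0$ exactly inside the triangle $T=\{\theta_1,\theta_2,\theta_3\ge0\}$, where $\log V$ is strictly concave. So for $0<a<\max V$, the set $K=\{V\ge a\}$ is a smooth convex body, invariant under permutations of the $\theta_i$. Let $[t_-,t_+]$ be the range of each $\theta_i$ on $K$.

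Take $p=h_T-h_{-T}$, where $h_T$ is the support function of $T$. With $\nu$ the outer normal, the symmetry of mixed areas gives
\[
\int_{\partial K}h_T(\nu)\,ds=\int_{\partial T}h_K(\nu)\,ds=1-3t_-,\qquad\int_{\partial K}h_{-T}(\nu)\,ds=3t_+-1 .
\]
Since $\nabla V$ points inwards, $\sigma_V(a)=3(t_-+t_+)-2$.

The maximum of $V$ on $T\cap\{\theta_1=t\}$ is $b(t)=2\sin\pi t+\sin2\pi t$, which is largest at $t=\frac13$. For $0<s\le\frac13$,
\[
b(\tfrac13+s)-b(\tfrac13-s)=2\sin\pi s\,(1-\cos\pi s)>0 .
\]
Hence $t_-+t_+>\frac23$, that is, $\sigma_V(a)>0$. Also $\sigma_V(a)\to1$ as $a\to0$, and $\sigma_V(a)\to0$ as $a\to\max V$. Since $V$ is odd, $\sigma_V$ is even. So $\sigma_V$ is continuous and non-negative on $\R$, and positive on $(\min V,\max V)$. This interval has length $3\sqrt3>1$, and both properties follow.

\smallskip
\textbf{Genericity.} Take $p(\xi)=(\xi_1+i\xi_2)^3/|\xi|^2$. Let $\sigma^*_V$ denote either $\sigma_V$ or $\sum_k\sigma_V(\cdot+k)$; the argument is the same for both. Within distance $r$ of a non-degenerate critical point, a level set has area $O(r^{d-1})$, locally uniformly in $V$. So $\sigma^*_V(a)$ is continuous in $(V,a)$ when $V$ ranges over the open and dense set of Morse functions. By Baire's theorem, applied to intervals with rational endpoints, it suffices to prove the following. If $J$ is a compact interval in $(\min V,\max V)$, then $V$ is a limit of Morse functions with $\sigma^*\ne0$ on $J$.

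We may assume that $V$ is a Morse trigonometric polynomial which is not constant on any line contained in a slice. Indeed, in degree $n>d$, being constant on a given closed line imposes at least $n$ independent linear conditions, while the lines of a given rational direction depend on $d-1$ parameters. A line of irrational direction is dense in its slice, so it needs no separate treatment.

For $a\in J$, the level set $\{V=a\}$ contains a piece of smooth hypersurface. By analyticity, it contains no segment lying in a slice. So it has a point $\theta_a$ where $\nabla V\neq0$ and where the level curve within the slice has non-zero curvature.

For a $C^1$-small field $Y:\T^d\to\R^2\times\{0\}$, put $V_Y=V\circ(\mathrm{Id}+Y)^{-1}$. A change of variables gives
\[
\sigma_{V_Y}(a)=\int_{\{V=a\}}\frac{p\big(\mathrm{cof}(I+\nabla Y)\,\nabla V\big)}{|dV|}\,dS,
\]
where $\mathrm{cof}$ is the $2\times2$ cofactor matrix. This is differentiable in $Y$, with derivative continuous in $(Y,a)$. It is also locally Lipschitz in $a$ away from the critical values of $V$.

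Let $Y$ be supported near $\theta_a$, and write $\nu=\nabla V/|\nabla V|=(\cos\alpha,\sin\alpha)$. Integration by parts along the level curves shows that the derivative of $\sigma^*_{V_Y}(a)$ at $0$, in the direction $Y$, is
\[
\pm8\iint e^{3i\alpha}\,\frac{d\alpha}{ds}\,(Y\cdot\nu)\,ds\,d\theta_3\cdots d\theta_d .
\]
Since $d\alpha/ds\neq0$, these values fill $\C$. Trigonometric polynomials are dense in $C^1$, and $J$ is compact. So there is a finite-dimensional space $\mathcal Y$ of trigonometric polynomial fields, and a ball about $0$ in $\mathcal Y$, on which $Y\mapsto\sigma^*_{V_Y}(a)$ is a submersion for every $a\in J$.

Finitely many $a\in J$ are congruent mod $1$ to a critical value. For each of them, the zeros of this submersion form a null set in $\mathcal Y$. Over the other values of $a$, the implicit function theorem shows that the zero set in $\mathcal Y\times J$ is locally a Lipschitz graph over $\dim\mathcal Y-1$ variables. Its projection to $\mathcal Y$ is therefore null. Thus, for almost every small $Y$, the Morse function $V_Y$ has $\sigma^*_{V_Y}\neq0$ on $J$. Since $V$ and $Y$ are entire, $V_Y\to V$ in $C^\omega_h$ as $Y\to0$.
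\end{proof}

\end{document}
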